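# Hyperbolic metrics globally minimize the $L^{n/2}$-norm of curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed hyperbolic manifold of any dimension $n\ge3$, we prove that the hyperbolic metric is the unique global minimizer of $\int|\mathrm{Rm}|^p$ at fixed volume, for every $p\ge n/2$. This follows from a sharp lower bound for the $L^{n/2}$-norm of the negative part of the Ricci tensor. That bound removes the pointwise curvature hypothesis from the Besson–Courtois–Gallot volume theorem.

**Conventions.** The manifolds $M$ and $X$ are closed, connected and of dimension $n\ge3$. Metrics are smooth. The squared norm of a tensor is the sum of the squares of its components in an orthonormal frame. We write $s$ for scalar curvature, $s_-=\max(-s,0)$, $W$ for the Weyl tensor, and $A^\circ$ for the trace-free part of $A$. We split $\mathrm{Ric}=\mathrm{Ric}^+-\mathrm{Ric}^-$ into its positive and negative spectral parts. A hyperbolic metric has curvature $-1$, so it has $|\mathrm{Rm}|^2=2n(n-1)$ and $|\mathrm{Ric}^-|=(n-1)\sqrt n$.

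## 1. Introduction

Maity [M1] proved that hyperbolic metrics are strict *local* minimizers of
$$\mathcal R_p(g)=\int|\mathrm{Rm}_g|^p\,dv_g$$
at fixed volume when $p\ge n/2$. The question behind that work is whether they are *global* minimizers. For $n=3$ and $p=3/2$ this is the conjecture of Anderson quoted in [M1]. For the general problem of minimizing $\mathcal R_{n/2}$, see [Be, Ch. 11].

### Previously known results

The following are the strongest results I know. This account and the references are from memory.

* **Local results.** Besson, Courtois and Gallot [BCG1] proved local minimality for $\int|s|^{n/2}$. Gursky and Viaclovsky [GV] treated quadratic functionals. Maity [M2] extended [M1] to rank one symmetric spaces.
* **Dimension 3.** Perelman's work implies that hyperbolic metrics minimize $\int s_-^{3/2}$ (see [KL, §93]). This settles Anderson's conjecture.
* **Even dimensions.** The Chern–Gauss–Bonnet formula gives global minimality of $\mathcal R_2$ in dimension 4, and a positive lower bound for $\mathcal R_{n/2}$ in all even dimensions. It gives no lower bound involving only Ricci curvature.
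* **Pointwise bounds.** Suppose $\mathrm{Ric}_g\ge-(n-1)g$. Gromov [Gr] bounded the simplicial volume by a multiple of the volume. Besson, Courtois and Gallot [BCG2] proved the sharp inequality $\mathrm{Vol}(M,g)\ge|\deg f|\,\mathrm{Vol}(X)$ for maps $f$ to a hyperbolic manifold $X$.
* **Integral bounds.** Gallot [Ga] and Petersen–Wei [PW] developed comparison theory under $L^p$ bounds on Ricci curvature. It requires $p>n/2$, and its constants degenerate at $p=n/2$.

### New results

**Theorem A.** Let $f:(M,g)\to(X,g_0)$ be a continuous map of oriented $n$-manifolds, where $\sec_{g_0}\le-1$. Then
$$\int_M|\mathrm{Ric}_g^-|^{n/2}\,dv_g\ \ge\ \big((n-1)\sqrt n\big)^{n/2}\,|\deg f|\,\mathrm{Vol}(X,g_0).$$
If $g_0$ is hyperbolic and $\deg f\neq0$, equality holds if and only if, after multiplying $g$ by a constant, $f$ is homotopic to a Riemannian covering.

There is no hypothesis on $g$. If $\mathrm{Ric}\ge-(n-1)g$, then $|\mathrm{Ric}^-|\le(n-1)\sqrt n$, so Theorem A contains the volume inequality of [BCG2].

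**Theorem B.** Let $(X,g_0)$ be hyperbolic and $n/2\le p<\infty$. Every metric $g$ on $X$ with the same volume as $g_0$ satisfies
$$\mathcal R_p(g)\ge\mathcal R_p(g_0),$$
with equality only if $g$ is isometric to $g_0$. The same holds for $\int|\mathrm{Ric}|^p$. Moreover, for $n\ge4$,
$$\mathcal R_{n/2}(g)-\mathcal R_{n/2}(g_0)\ \ge\ \int_X\Big(|W|^2+\frac{2n}{(n-1)(n-2)}|\mathrm{Ric}^\circ|^2\Big)^{n/4}dv_g. \tag{1}$$

The range of $p$ is optimal, since for $p<n/2$ the infimum is zero (Gromov; see [M1]).

Schoen [Sc] conjectured that every metric on a hyperbolic manifold with $s\ge-n(n-1)$ has at least the hyperbolic volume. We obtain this up to an explicit error, quadratic in $\mathrm{Ric}^\circ$.

**Theorem C.** In the setting of Theorem A, let $n\ge4$ and $s_g\ge-n(n-1)$. Then
$$\big(|\deg f|\,\mathrm{Vol}(X,g_0)\big)^{4/n}\le\mathrm{Vol}(M,g)^{4/n}+\frac{\|\mathrm{Ric}_g^\circ\|_{L^{n/2}}^2}{2n(n-1)^2}.$$

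The method also gives an explicit critical-exponent form of Gromov's bound on the simplicial volume $\|M\|$.

**Theorem D.** Every oriented $(M,g)$ satisfies
$$\|M\|\le\sqrt{n!}\;n^{-n/4}\int_M|\mathrm{Ric}^-|^{n/2}\,dv_g.$$

The main contribution is the sharp constant in Theorems A and B. To my knowledge, Theorem A is new for all $n\ge4$, and the global minimality of $\mathcal R_p$ is new for all $n\ge5$. For $n=3$ we obtain a proof of Anderson's conjecture without Ricci flow. I do not prove Schoen's conjecture itself, nor a sharp global result for spheres, products or other symmetric spaces.

### Method and credit

We construct a tensor $P\ge0$ on $M$ such that
$$|\deg f|\,\mathrm{Vol}(X)\ \le\ \int_M\sqrt{\det P}\ \le\ \int_M\Big(\frac{|\mathrm{Ric}^-|}{(n-1)\sqrt n}\Big)^{n/2}.$$
It is a limit of normalized Fisher information metrics of equivariant families of probability measures on $\pi_1M$.

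The use of such families goes back to Gromov [Gr], and the first inequality is the barycenter method of [BCG2]. That method normally builds the measures from distance functions and controls them by volume comparison. We use almost harmonic functions instead, and control them by the Bochner formula.

Applying the Bochner formula to the logarithm of a harmonic function is Yau's technique. Sharp and averaged versions under pointwise Ricci bounds appear in work of Li–Wang, Ledrappier and X. Wang; see [Wa, LW]. The new ingredient here is the weighted integral estimate of Proposition 2.

We quote two results from [BCG2], both valid for $n\ge3$.

**(BCG-a)** (Appendix B.) If $K$ is a positive definite symmetric $n\times n$ matrix of trace $1$, then
$$\frac{\sqrt{\det K}}{\det(I-K)}\le\Big(\frac{n}{(n-1)^2}\Big)^{n/2}.$$
The left side is nondecreasing in each eigenvalue, so the bound also holds when $K\ge0$ and $\operatorname{tr}K<1$.

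**(BCG-b)** (The equality case of the main theorem, combined with Bishop's inequality.) Let $f:M\to X$ have nonzero degree, with $X$ hyperbolic. If $\mathrm{Ric}_g\ge-(n-1)g$ and $\mathrm{Vol}(M,g)=|\deg f|\,\mathrm{Vol}(X)$, then $f$ is homotopic to a Riemannian covering.

## 2. An almost harmonic partition of unity

From now on,
$$m=n-1,\qquad r=n/2,\qquad \Delta=\operatorname{tr}\nabla^2.$$
Let $\widetilde M$ be the universal cover of $(M,g)$, with deck group $\Gamma$. Choose $0\le\chi\in C_c^\infty(\widetilde M)$ whose translates $\chi_\gamma=\chi\circ\gamma^{-1}$ sum to $1$. For $0<\varepsilon\le1$, put
$$G_\varepsilon=\int_0^\infty e^{-\varepsilon\tau}e^{\tau\Delta}\chi\,d\tau,\qquad \mu_\gamma=\varepsilon\,G_\varepsilon\circ\gamma^{-1}.$$
Then $G_\varepsilon$ is smooth, $G_\varepsilon\ge G_1>0$, and $(\varepsilon-\Delta)G_\varepsilon=\chi$. The heat semigroup commutes with $\Gamma$. It preserves constants because $\widetilde M$ has bounded geometry. Hence
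$$\sum_\gamma\mu_\gamma=1,\qquad \mu_{\sigma\gamma}(\sigma x)=\mu_\gamma(x),\qquad \Delta\mu_\gamma=\varepsilon(\mu_\gamma-\chi_\gamma). \tag{2}$$

Constants denoted by $C$, $C_j$ or $O(\cdot)$ may depend on $(M,g,\chi)$, but not on $\varepsilon$, $\gamma$ or the point. They disappear from the final inequalities.

**Lemma 1.** For every $j\ge1$, we have $|\nabla^j\mu_\gamma|\le C_j\mu_\gamma$.

*Proof.* We have $\Delta G_\varepsilon=(\varepsilon-\chi/G_\varepsilon)G_\varepsilon$, and the coefficient is bounded in absolute value by $1+\max(\chi/G_1)$. Fix a small radius $a>0$. Harnack's inequality [GT, Thm. 8.20] and bounded geometry give
$$\sup_{B(x,a)}G_\varepsilon\le CG_\varepsilon(x).$$
Also
$$\|\chi\|_{C^j(B(x,a))}\le C_jG_1(x)\le C_jG_\varepsilon(x),$$
because the left side vanishes for $x$ outside a fixed compact set. Interior Schauder estimates for $(\varepsilon-\Delta)G_\varepsilon=\chi$ now give the claim. ∎

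For a family of tensors $T_\gamma$, write $\mathbb E\,T=\sum_\gamma\mu_\gamma T_\gamma$. Omitting the index $\gamma$, define
$$\xi=d\log\mu,\qquad q=|\xi|^2,\qquad S=\nabla\xi,\qquad \eta=\frac{\Delta\mu}{\mu}=\operatorname{tr}S+q.$$
By Lemma 1, these quantities and all their derivatives are uniformly bounded. By Dini's theorem, $\sum\mu_\gamma$ converges locally uniformly. Therefore the average of any polynomial expression in these quantities may be differentiated term by term. Each such average descends to $M$ and has derivatives bounded independently of $\varepsilon$.

From (2) we get $\mu\eta=\varepsilon(\mu-\chi)$ and $\mu\,d\eta=\varepsilon(\chi\xi-d\chi)$. Summing over $\gamma$ gives
$$\mathbb E\eta=0,\qquad \mathbb E|\eta|+\mathbb E|d\eta|=O(\varepsilon). \tag{3}$$

Define
$$H_\varepsilon=\mathbb E(\xi\otimes\xi),\qquad P_\varepsilon=\frac n{m^2}H_\varepsilon .$$
By Arzelà–Ascoli, along some sequence $\varepsilon\to0$ the tensors $P_\varepsilon$ converge uniformly to a continuous tensor $P\ge0$. Fix this sequence, and put
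$$u=\tfrac1n\operatorname{tr}P,\qquad U=\{u>0\}.$$
Traces, determinants and integrals on $M$ are taken with respect to $g$.

## 3. The curvature estimate

**Proposition 2.** For every $(M,g)$,
$$\int_Uu^{r-2}\Big(u^2+\frac1m|P^\circ|^2\Big)\ \le\ \frac1{nm}\int_Uu^{r-2}\langle-\mathrm{Ric},P\rangle . \tag{4}$$

Both integrands are bounded, since $|P|\le nu$ and $r>1$.

*Proof.* Write $H=H_\varepsilon$ and $h=\operatorname{tr}H=\mathbb Eq$.

**Step 1: the averaged Bochner formula.** Since $\Delta\log\mu=\eta-q$, Bochner's formula gives
$$\tfrac12\Delta q=|S|^2+\mathrm{Ric}(\xi,\xi)+\langle\xi,d\eta-dq\rangle.$$
Using $d\mu=\mu\xi$ and $\Delta\mu=\mu\eta$, we obtain
$$\tfrac12\Delta(\mu q)=\mu\Big(|S|^2+\mathrm{Ric}(\xi,\xi)+\langle\xi,d\eta\rangle+\tfrac12q\eta\Big).$$
Summing and using (3) gives
$$\tfrac12\Delta h=\mathbb E|S|^2+\langle\mathrm{Ric},H\rangle+O(\varepsilon). \tag{5}$$

**Step 2: subtracting the hyperbolic model.** Define the trace-free tensor
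$$B=S+\frac1m(qg-\xi\otimes\xi)-\frac\eta ng.$$
It vanishes when $\mu$ is the Poisson kernel of hyperbolic space. Also define the one-forms
$$Y=\mathbb E(q\xi),\qquad Z=\mathbb E\big(B(\xi,\cdot)\big).$$
The tensor $qg-\xi\otimes\xi$ annihilates $\xi$ and has squared norm $mq^2$. Therefore
$$dq=2B(\xi,\cdot)+\frac{2\eta}n\xi,\qquad |S|^2=|B|^2+\frac2mB(\xi,\xi)+\frac{q^2}m+O(|\eta|). \tag{6}$$
Differentiating $h=\sum\mu q$ and $Y=\sum q\,d\mu$ gives
$$dh=Y+2Z+O(\varepsilon),\qquad \operatorname{div}Y=2\,\mathbb E\big(B(\xi,\xi)\big)+O(\varepsilon). \tag{7}$$
Combining (5), (6) and (7), we find
$$\langle-\mathrm{Ric},H\rangle=\mathbb E|B|^2+\frac1m\mathbb E(q^2)+\operatorname{div}\Big(\frac Ym-\frac{dh}2\Big)+O(\varepsilon). \tag{8}$$

**Step 3: means and variances.** Differentiating $\sum\mu=1$ once and twice gives $\mathbb E\xi=0$ and $\mathbb ES=-H$. Hence
$$\mathbb EB=-H+\frac1m(hg-H)=-\frac nmH^\circ .$$
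Put
$$D=\mathbb E|B-\mathbb EB|^2+\frac1m\mathbb E\big((q-h)^2\big)\ \ge0.$$
Then (8) becomes
$$\langle-\mathrm{Ric},H\rangle-\frac{h^2}m-\frac{n^2}{m^2}|H^\circ|^2=D+\operatorname{div}\Big(\frac Ym-\frac{dh}2\Big)+O(\varepsilon). \tag{9}$$
Because $\mathbb E\xi=0$, we may write
$$Y=\mathbb E\big((q-h)\xi\big),\qquad Z=\mathbb E\big((B-\mathbb EB)(\xi,\cdot)\big).$$
A trace-free symmetric matrix $A$ satisfies $|Av|^2\le\frac mn|A|^2|v|^2$. Cauchy–Schwarz therefore gives
$$|Y|^2\le h\,\mathbb E\big((q-h)^2\big),\qquad |Z|^2\le\frac mn\,h\,\mathbb E|B-\mathbb EB|^2.$$
Consequently,
$$hD\ge\frac1m|Y|^2+\frac nm|Z|^2. \tag{10}$$

**Step 4: the variance absorbs the divergence.** Let $k=r-2$, fix $\delta>0$, and put $w=h+\delta$ and $T=Y+2Z$. Multiply (9) by $w^k$ and integrate by parts. Using (7), (10) and $w\ge h$, we get
$$\int_Mw^k\Big(\langle-\mathrm{Ric},H\rangle-\frac{h^2}m-\frac{n^2}{m^2}|H^\circ|^2\Big)\ \ge\ \int_Mw^{k-1}Q-C_\delta\,\varepsilon, \tag{11}$$
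where
$$Q=\frac1m|Y|^2+\frac nm|Z|^2+\frac k2|T|^2-\frac km\langle T,Y\rangle.$$
If $n\ge4$, then $0\le k\le2m$, and
$$Q=\frac1m\Big|Y-\frac k2T\Big|^2+\frac nm|Z|^2+\frac k2\Big(1-\frac k{2m}\Big)|T|^2\ \ge0.$$
If $n=3$, then $m=2$ and $k=-\frac12$. Substituting $T=Y+2Z$ gives
$$Q=\tfrac12\big(|Y|^2-\langle Y,Z\rangle+|Z|^2\big)\ \ge0.$$

So the left side of (11) is at least $-C_\delta\varepsilon$. Let $\varepsilon\to0$ along our sequence. Then $H\to\frac{m^2}nP$ and $h\to m^2u$ uniformly. Dividing by $m^3$, we obtain
$$\int_M(m^2u+\delta)^k\Big(\frac1{nm}\langle-\mathrm{Ric},P\rangle-u^2-\frac1m|P^\circ|^2\Big)\ge0.$$
The expression in the large parentheses is bounded in absolute value by $Cu$, and $k\ge-\frac12$. Letting $\delta\to0$ gives (4) by dominated convergence. ∎

The term $|P^\circ|^2$ in (4) is what allows a sharp bound in terms of the Euclidean norm of $\mathrm{Ric}^-$.

**Proposition 3.** Let $\rho=|\mathrm{Ric}^-|/(m\sqrt n)$. Then
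$$\int_M\sqrt{\det P}\ \le\ \int_Mu^r\ \le\ \int_M\rho^r. \tag{12}$$
If $\int u^r=\int\rho^r>0$, then $g$ is Einstein with negative scalar curvature.

*Proof.* The first inequality is the arithmetic–geometric mean inequality.

On $U$, define $t=|P^\circ|^2/(nu^2)$, so that $|P|^2=nu^2(1+t)$. Since $P\ge0$, we have $0\le t\le n-1$ and
$$\frac1{nm}\langle-\mathrm{Ric},P\rangle\le\frac1{nm}\langle\mathrm{Ric}^-,P\rangle\le\rho\,u\sqrt{1+t}. \tag{13}$$
Thus (4) gives
$$\int_Uu^r\Big(1+\frac nmt\Big)\le\int_U\rho\,u^{r-1}\sqrt{1+t}.$$
Put $\beta=\frac r{2(r-1)}$. Young's inequality gives
$$r\rho\,u^{r-1}\sqrt{1+t}\le\rho^r+(r-1)u^r(1+t)^\beta. \tag{14}$$
Hence
$$\int_Uu^r\varphi(t)\le\int_U\rho^r,\qquad\text{where}\quad \varphi(t)=r\Big(1+\frac nmt\Big)-(r-1)(1+t)^\beta .$$
We have $\varphi(0)=1$ and
$$\varphi'(t)=r\Big(\frac nm-\frac12(1+t)^{\beta-1}\Big).$$
If $n\ge4$, then $\beta\le1$. If $n=3$, then $(1+t)^{\beta-1}=\sqrt{1+t}\le\sqrt3$. In both cases $\varphi'>0$ on $[0,n-1]$. So $\varphi(t)\ge1$, with equality only at $t=0$. This proves (12).

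Suppose now that $\int u^r=\int\rho^r>0$. Then $U$ is nonempty and $t=0$ on $U$. By continuity, (13) and (14) are equalities everywhere on $U$. Equality in (14) gives $\rho=u$. Since $P=ug$, equality in (13) forces $\mathrm{Ric}^+=0$ and makes $\mathrm{Ric}^-$ proportional to $g$. Hence
$$\mathrm{Ric}=-mu\,g\quad\text{on }U.$$
By Schur's lemma, $u$ is a positive constant on each component of $U$. Since $u$ is continuous on $M$, each component is closed as well as open. Therefore $U=M$ and $g$ is Einstein. ∎

## 4. The volume estimate

This section adapts the barycenter argument of [BCG2] to the measures $\mu_\gamma$.

**Proposition 4.** In the setting of Theorem A,
$$|\deg f|\,\mathrm{Vol}(X,g_0)\le\int_M\sqrt{\det P}.$$

*Proof.* By uniform convergence, it suffices to prove this for each $P_\varepsilon$.

Fix $o\in\widetilde X$. The group $\Gamma$ acts on $\widetilde X$ through $f_*:\Gamma\to\pi_1X$. Define the smooth functions
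$$b_\gamma(y)=\log\cosh d\big(y,f_*(\gamma)o\big).$$
The curvature of $\widetilde X$ is at most $-1$ and is bounded below. Hessian comparison gives
$$|db_\gamma|<1,\qquad g_0-db_\gamma\otimes db_\gamma\ \le\ \nabla^2b_\gamma\ \le\ C_X\,g_0. \tag{15}$$
For $x\in\widetilde M$, put
$$\mathcal B_x(y)=\sum_\gamma\mu_\gamma(x)\big(b_\gamma(y)-b_\gamma(o)\big).$$
The series converges because $|b_\gamma(y)-b_\gamma(o)|\le d(y,o)$. By (15), it defines a $C^2$ function with positive definite Hessian.

Choose finitely many $\gamma$ carrying total mass at least $3/4$. For these, use $b_\gamma(y)\ge d(y,o)-\text{const}$. For the others, use the Lipschitz bound. This gives
$$\mathcal B_x(y)\ge\tfrac12d(y,o)-C_x.$$
So $\mathcal B_x$ has a unique critical point $F(x)$, characterized by
$$\sum_\gamma\mu_\gamma(x)\,db_\gamma|_{F(x)}=0. \tag{16}$$

By Lemma 1 and (15), the sum $\sum\mu_\gamma(x)\,db_\gamma|_y$ is $C^1$ in $(x,y)$. The implicit function theorem shows that $F$ is $C^1$. By (2) and uniqueness, $F$ is $f_*$-equivariant. It therefore descends to a map $M\to X$, which is homotopic to $f$ along geodesics.

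At the point $F(x)$, set
$$K=\sum\mu_\gamma(x)\,db_\gamma\otimes db_\gamma,\qquad L=\sum\mu_\gamma(x)\nabla^2b_\gamma.$$
Then $\operatorname{tr}K<1$ and $L\ge I-K>0$. Differentiating (16) and applying Cauchy–Schwarz gives
$$|L(dF(v),v')|=\Big|\sum\mu_\gamma\,\xi_\gamma(v)\,db_\gamma(v')\Big|\le H_\varepsilon(v,v)^{1/2}K(v',v')^{1/2}.$$
Thus, for every $\delta>0$, the operator
$$(K+\delta I)^{-1/2}\,L\,dF\,(H_\varepsilon+\delta I)^{-1/2}$$
has operator norm at most $1$. Take determinants, let $\delta\to0$, and apply (BCG-a):
$$|\operatorname{Jac}F|\le\frac{\sqrt{\det K}}{\det(I-K)}\sqrt{\det H_\varepsilon}\le\Big(\frac n{m^2}\Big)^{n/2}\sqrt{\det H_\varepsilon}=\sqrt{\det P_\varepsilon}.$$
Finally, $|\deg f|\,\mathrm{Vol}(X,g_0)\le\int_M|\operatorname{Jac}F|$. ∎

## 5. Proofs of the theorems

### Proof of Theorem A

Propositions 3 and 4 give
$$|\deg f|\,\mathrm{Vol}(X,g_0)\le\int_M\sqrt{\det P}\le\int_Mu^r\le\int_M\rho^r,$$
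which is the stated inequality.

Suppose equality holds, $g_0$ is hyperbolic and $\deg f\ne0$. By Proposition 3, $g$ is Einstein with negative scalar curvature. The integral $\int\rho^r$ is scale invariant, so we may assume $\mathrm{Ric}=-(n-1)g$. Then $\rho=1$ and $\mathrm{Vol}(M,g)=|\deg f|\,\mathrm{Vol}(X,g_0)$. By (BCG-b), $f$ is homotopic to a Riemannian covering. The converse is immediate. ∎

### Proof of Theorem B

The orthogonal decomposition of the curvature tensor is
$$|\mathrm{Rm}|^2=|W|^2+\frac4{n-2}|\mathrm{Ric}^\circ|^2+\frac{2s^2}{n(n-1)}.$$
Since $|\mathrm{Ric}|^2=|\mathrm{Ric}^\circ|^2+s^2/n$, this can be rewritten as
$$|\mathrm{Rm}|^2=\frac2{n-1}|\mathrm{Ric}|^2+|W|^2+\frac{2n}{(n-1)(n-2)}|\mathrm{Ric}^\circ|^2. \tag{17}$$
Apply Theorem A to the identity map, passing to the orientable double cover if necessary. Since $|\mathrm{Ric}|\ge|\mathrm{Ric}^-|$, we get
$$\mathcal R_{n/2}(g)\ge\Big(\frac2{n-1}\Big)^{n/4}\int_X|\mathrm{Ric}_g|^{n/2}\,dv_g\ge\big(2n(n-1)\big)^{n/4}\mathrm{Vol}(X,g_0)=\mathcal R_{n/2}(g_0).$$
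This proves both minimization statements for $p=n/2$. The volumes agree, and the curvature norms of $g_0$ are constant, so Hölder's inequality gives the statements for $p>n/2$.

Equality in any of these statements forces equality in Theorem A. Then $g$ has constant negative curvature. Mostow rigidity and the volume normalization show that $g$ is isometric to $g_0$.

For $n\ge4$, apply $(a+b)^{n/4}\ge a^{n/4}+b^{n/4}$ to (17) before integrating. This gives (1). ∎

### Proof of Theorem C

Put
$$\rho_1^2=\frac{s_-^2}{n^2m^2}+\frac{|\mathrm{Ric}^\circ|^2}{2nm^2},$$
and keep $t$ and $\beta$ as in Proposition 3. On $U$, Cauchy–Schwarz gives
$$\frac1{nm}\langle-\mathrm{Ric},P\rangle\le\frac u{nm}\Big(s_-+\sqrt{nt}\,|\mathrm{Ric}^\circ|\Big)\le\rho_1u\sqrt{1+2t}.$$
Using (4) and Young's inequality as before,
$$\int_Uu^r\Big[r\Big(1+\frac nmt\Big)-(r-1)(1+2t)^\beta\Big]\le\int_M\rho_1^r.$$
Since $n\ge4$, we have $\beta\le1$, so $(r-1)(1+2t)^\beta\le r-1+rt$. The bracket is therefore at least $1$. By Proposition 4 and the first inequality in (12),
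$$\big(|\deg f|\,\mathrm{Vol}(X,g_0)\big)^{4/n}\le\|\rho_1^2\|_{L^{n/4}}.$$
Now use $s_-\le nm$ and the triangle inequality in $L^{n/4}$. ∎

### Proof of Theorem D

We use two standard facts. First, Gromov's duality and mapping theorems [Gr] give
$$\|M\|=\sup_c|\langle c,[M]\rangle|.$$
Here $c:\Gamma^{n+1}\to[-1,1]$ ranges over the alternating $\Gamma$-invariant cocycles, regarded as classes in $H^n(M;\mathbb R)$.

Second, for any smooth, locally finite, equivariant partition of unity $(\nu_\gamma)$ on $\widetilde M$, the class of $c$ is represented by the Whitney form
$$\omega_c(\nu)=\sum_{\gamma_0,\dots,\gamma_n}c(\gamma_0,\dots,\gamma_n)\,\nu_{\gamma_0}\,d\nu_{\gamma_1}\wedge\dots\wedge d\nu_{\gamma_n}.$$

To apply this to $\mu$, choose compactly supported cutoffs $0\le\zeta_j\le1$ with $|d\zeta_j|\le1$, equal to $1$ on an exhaustion of $\widetilde M$. For large $j$, divide the functions $(\zeta_j\circ\gamma^{-1})\mu_\gamma$ by their sum to obtain a locally finite partition $\nu^j$. Lemma 1 and the locally uniform convergence of $\sum\mu_\gamma$ give
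$$\sum_\gamma\big(|\nu^j_\gamma-\mu_\gamma|+|d\nu^j_\gamma-d\mu_\gamma|\big)\to0$$
uniformly on a compact fundamental domain. Hence $\langle c,[M]\rangle=\int_M\omega_c(\mu)$.

By Cauchy–Schwarz and the Cauchy–Binet formula,
$$|\omega_c(\mu)|\le\Big(\sum_{\gamma_1,\dots,\gamma_n}\mu_{\gamma_1}\cdots\mu_{\gamma_n}|\xi_{\gamma_1}\wedge\dots\wedge\xi_{\gamma_n}|^2\Big)^{1/2}=\sqrt{n!\,\det H_\varepsilon}.$$
Integrate, let $\varepsilon\to0$, and apply Proposition 3:
$$\|M\|\le\sqrt{n!}\,\Big(\frac{m^2}n\Big)^{n/2}\int_M\rho^{n/2}=\sqrt{n!}\,\Big(\frac mn\Big)^{n/2}n^{-n/4}\int_M|\mathrm{Ric}^-|^{n/2}.$$
Since $m<n$, the theorem follows. ∎
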